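\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,enumitem}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}

\begin{document}
\title{Disjoint odd-cycle transversals and\\ $(2k+1\colon k)$-colorings of planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Naserasr conjectured that planar graphs of odd girth at least $2k+3$ are $(2k+1\colon k)$-colorable. For general $k$, the known sufficient conditions require girth or odd girth about $4k$. We prove that girth at least $2k+49$ suffices, and that odd girth at least $2k+30\sqrt{k}+400$ suffices. Thus the conjecture holds asymptotically, and its girth version holds up to an additive constant. It follows that, for all $a>2b$, the least girth that forces a planar graph to be $(a\colon b)$-colorable is $\frac{2b}{a-2b}+O(1)$.
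\end{abstract}

\section{Introduction}\label{sec:intro}

Graphs in this paper are finite and have no loops or parallel edges, while multigraphs may have both. The \emph{girth} and the \emph{odd girth} of a graph are the minimum lengths of a cycle and of an odd cycle. We write $[a]=\{1,\ldots,a\}$. An \emph{$(a\colon b)$-coloring} gives each vertex a $b$-element subset of $[a]$ so that the ends of every edge have no common color. Equivalently, it is a homomorphism to the Kneser graph $K(a,b)$. The \emph{fractional chromatic number} $\chi_f(G)$ is the infimum of $\frac ab$ over all such colorings of $G$.

We study the following extension of Gr\"otzsch's theorem, which is its case $k=1$.

\begin{conjecture}[Naserasr {\cite[Conjecture~3.3]{Nas13}}]\label{conj}
For every $k\ge1$, planar graphs of odd girth at least $2k+3$ are $(2k+1\colon k)$-colorable.
\end{conjecture}

Odd girth $2k+1$ is not enough~\cite{Nas13}. For $k=2$, odd girth $9$ suffices by a theorem of Dvo\v{r}\'ak, \v{S}krekovski, and Valla~\cite{DSV}. For general $k$, the conclusion was obtained for girth $8k-4$ by Pirnazar and Ullman~\cite{PU}, and it follows for odd girth $6k+1$ from the work of Lov\'asz, Thomassen, Wu, and Zhang~\cite{LTWZ}. Two recent preprints lower the coefficient of $k$ to $4$. The proof of the Chen--Raspaud conjecture by Wu and Lu~\cite{WuLu} gives girth $4k+2$. Naserasr~\cite{Nas26} showed that odd girth $4k+3$ even gives a homomorphism to the cycle $C_{2k+1}$. The latter route cannot give a smaller coefficient, because some planar graphs of odd girth $4k-1$ do not map to $C_{2k+1}$; see~\cite{Nas26}.

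Hu, Li, and Wang~\cite{HLW} reached the conjectured threshold for the fractional relaxation, under a girth assumption: planar graphs of girth at least $2k+3$ have $\chi_f<\frac{2k+1}{k}$. Their proof uses linear programming duality and does not limit the number of colors. Here we obtain the optimal coefficient $2$ with exactly $2k+1$ colors.

\begin{theorem}\label{thm:girth}
For every $k\ge1$, every planar graph of girth at least $2k+49$ is $(2k+1\colon k)$-colorable.
\end{theorem}

\begin{theorem}\label{thm:odd}
For every $k\ge1$, every planar graph of odd girth at least $2k+30\sqrt k+400$ is $(2k+1\colon k)$-colorable.
\end{theorem}

These theorems extend to all Kneser graphs.

\begin{corollary}\label{cor:ab}
Let $a>2b$ be positive integers and let $k=\lceil \frac{b}{a-2b}\rceil$. Every planar graph of girth at least $2k+49$, or of odd girth at least $2k+30\sqrt k+400$, is $(a\colon b)$-colorable.
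\end{corollary}

For $k\ge2$ we have $\chi_f(C_{2k-1})=2+\frac1{k-1}>\frac ab$. Hence the girth bound is best possible up to an absolute additive constant for every pair $(a,b)$.

An \emph{odd-cycle transversal} is a vertex set meeting all odd cycles, and an \emph{odd-cycle edge cover} is an edge set meeting all odd cycles. As in~\cite{HLW}, we turn an edge cover into a transversal by taking one end of each edge. We do so for $k$ covers at once, keeping all the chosen ends distinct and pairwise nonadjacent.

\begin{proposition}\label{prop:oct}
Let $k\ge1$ be an integer, and let $\lambda\ge50$ and $g$ satisfy $(1-\frac{50}{\lambda})g>2k-2$. Every planar graph of girth at least $\lambda$ and odd girth at least $g$ has $k$ pairwise disjoint odd-cycle transversals whose union is independent. In particular, it is $(2k+1\colon k)$-colorable.
\end{proposition}

The covers come from edge-colorings of plane duals. Let $\delta(X)$ be the set of edges with exactly one end in $X$. A \emph{$d$-graph} is a $d$-regular multigraph with $|\delta(X)|\ge d$ whenever $|X|$ is odd. We need the following statement.

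\begin{proposition}\label{prop:edge}
Every planar $d$-graph is $d$-edge-colorable.
\end{proposition}

This was conjectured by Seymour; see~\cite{CES}. It is easy for $d\le2$ and equivalent to the Four Color Theorem~\cite{RSST} for $d=3$. The cases $d=4,5$ are due to Guenin~\cite{Guenin}, and the cases $d=6,7,8$ are proved in~\cite{DKK,CEKS,CES}, respectively. Since we need all $d$, we include a proof that reduces the cases $d\ge9$ to these results.

Section~\ref{sec:cover} proves Proposition~\ref{prop:edge} and derives the edge covers. Section~\ref{sec:proofs} proves Proposition~\ref{prop:oct} and the coloring theorems; it uses only Lemma~\ref{lem:covers} from Section~\ref{sec:cover}. Section~\ref{sec:conclusion} describes what is left of Conjecture~\ref{conj}.

\section{Disjoint odd-cycle edge covers}\label{sec:cover}

\subsection{Two recoloring lemmas}

Let the edges of a multigraph $Z$ be colored, not necessarily properly. If the colors $i$ and $j$ are absent from $\delta(Y)$, the \emph{$(i,j)$-swap on $Y$} exchanges them on the edges of $Z[Y]$. A path is \emph{$i$-free} if it has no edge of color $i$.

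\begin{lemma}\label{lem:swap}
Let $Z$ be a connected multigraph with edges colored from $[6]$. Let $p\ne p'$ be vertices such that $Z^+=Z+pp'$ is planar. Call an $(i,j)$-swap on $Y$ \emph{legal} if $p,p'\notin Y$ or $i,j\in[3]$. Then some sequence of legal swaps in $Z$ produces a $1$-free path from $p$ to $p'$.
\end{lemma}

\begin{proof}
Embed $Z^+$ in the plane and put $V=V(Z)$. A vertex set is \emph{connected} if it induces a connected subgraph of $Z$. Let $y,y'$ be distinct vertices of a connected set $Y$. A \emph{split} of $(Y,y,y')$ is a partition $(X,X')$ of $Y$ into connected sets, with $y\in X$ and $y'\in X'$, such that all edges of $Z$ between $X$ and $X'$ have one color. We call this the color of the split. We use two facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Let $A\ni y$ and $A'\ni y'$ be disjoint connected subsets of $Y$ that are not joined by an $i$-free path in $Z[Y]$. Then there is a split $(X,X')$ of color $i$ with $A\subseteq X$ and $A'\subseteq X'$. To find it, contract $A$ and $A'$ and take a minimal set of edges of color $i$ separating them.
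\item\label{F2} Partition $V$ into three sets that induce connected subgraphs of $Z^+$ and are pairwise adjacent in $Z^+$. The three sets of edges between them form, in the dual, three internally disjoint paths with the same ends. This holds because any two of these edge sets together form a minimal cut, and thus a dual cycle.
\end{enumerate}

A \emph{cell} is a connected set $Y\subseteq V\setminus\{p,p'\}$ such that $Z^+-Y$ is connected and the color changes at most three times along the dual cycle of $\delta(Y)$. In particular, at most three colors occur on $\delta(Y)$.

\begin{claim}\label{cl:cell}
Let $Y$ be a cell, let $y,y'\in Y$ be incident with $\delta(Y)$, and let the color $j$ be absent from $\delta(Y)$. Then swaps on subsets of $Y$ produce a $j$-free path from $y$ to $y'$ in $Z[Y]$.
\end{claim}

We use induction on $|Y|$ and may assume $y\ne y'$. Every split $(X,X')$ of $(Y,y,y')$ has a side that is a cell. Indeed, apply \ref{F2} to $X$, $X'$, and $V\setminus Y$. One of the two paths forming $\delta(Y)$ has at most one color change at its inner vertices. Together with the monochromatic third path, it forms a cycle with at most three changes.

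Let $\mathcal A$ consist of $\emptyset$ and all cells that are the side containing $y$ of some split. Define $\mathcal A'$ in the same way for $y'$. Choose disjoint $A\in\mathcal A$ and $A'\in\mathcal A'$ with $|A|+|A'|$ maximum. At most $3+1+1$ colors occur on $\delta(Y)\cup\delta(A)\cup\delta(A')$, so some color $i\in[6]$ is absent from this set.

There is an $i$-free path in $Z[Y]$ from $A\cup\{y\}$ to $A'\cup\{y'\}$. Otherwise \ref{F1} gives a split $(X,X')$ of color $i$ with $A\subseteq X$ and $A'\subseteq X'$, and we may assume that $X$ is a cell. Since $i$ occurs on $\delta(X)$, we have $X\ne A$, and the pair $(X,A')$ contradicts maximality.

A shortest such path has no edge inside $A$ or $A'$. Apply the induction hypothesis with color $i$ to each of $A,A'$ that is nonempty. This extends the path to an $i$-free path from $y$ to $y'$. If $i\neq j$, finish with the $(i,j)$-swap on $Y$. The claim is proved.

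\medskip
If $(V,p,p')$ has no split, the lemma follows from \ref{F1}. Otherwise choose a split $(X,Y)$ with $|X|$ minimum, say of color $c$, and take $j\in[3]\setminus\{c\}$. By \ref{F1} and minimality, there is a $j$-free path from $p$ to $Y$. Stop it at its first vertex $y$ in $Y$. It suffices to create a $j$-free path from $y$ to $p'$ by legal swaps on subsets of $Y$, since we can then exchange $1$ and $j$ on $V$.

If $y=p'$ or $(Y,y,p')$ has no split, this path already exists. Otherwise choose a split $(W,X')$ of $(Y,y,p')$ with $|X'|$ minimum, say of color $c'$, and take $j'\in[3]\setminus\{c,c'\}$. As before, $Z[Y]$ has a $j'$-free path from $p'$ that meets $W$ only in its last vertex $y'$. By \ref{F2} applied to $X,W,X'$, the set $W$ is a cell, and only $c$ and $c'$ occur on $\delta(W)$. Claim~\ref{cl:cell} gives a $j'$-free path from $y$ to $y'$ in $Z[W]$, and hence from $y$ to $p'$ in $Z[Y]$. If $j\ne j'$, the legal $(j,j')$-swap on $Y$ makes it $j$-free.
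\end{proof}

In the rest of this section, edge-colorings are proper and use the colors in $[d]$.

\begin{lemma}\label{lem:recolor}
Let $K$ be an edge-colored $d$-regular multigraph. Let $P,P'$ be disjoint vertex sets such that identifying $P$ to one vertex and $P'$ to another gives a planar multigraph. Call $X$ \emph{separating} if $P\subseteq X\subseteq V(K)\setminus P'$. Suppose that
\begin{enumerate}[label=(\arabic*)]
\item at least six edges join $P$ to $P'$, including three parallel edges $e_1,e_2,e_3$;
\item $|\delta(X)|>d$ for every separating set $X$ of odd size.
\end{enumerate}
Then $K$ has an edge-coloring, unchanged on the edges between $P$ and $P'$, with the following property for the color $j$ of one of $e_1,e_2,e_3$: for every separating $X$, some color other than $j$ occurs at least twice on $\delta(X)$.
\end{lemma}

\begin{proof}
If two edges between $P$ and $P'$ have the same color, choose $j$ different from it. We may therefore assume that these edges have distinct colors and include $e_1,\ldots,e_6$, where $e_i$ has color $i$. We prove the statement with $j=1$. Let $F_i$ be the class of color $i$, and put
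\[
B=(F_1\cup\cdots\cup F_6)\setminus\{e_1,\ldots,e_6\}.
\]
Let $L$ be a plane multigraph obtained by identifying $P$ to $p$ and $P'$ to $p'$.

For each $a>6$, all degrees of $F_a\cup F_2$ in $L$ are even, so its faces can be properly colored black and white. Do this so that $e_2$, traversed from $p'$ to $p$, has black on its left. Directing every edge of $F_a\cup F_2$ with black on its left makes indegree equal to outdegree at every vertex. We retain the directions on $F_a$ and call these edges \emph{arcs}. Since $e_2$ enters every separating set, we obtain:
\begin{itemize}
\item[$(*)$] If $X$ is separating and $\delta(X)\cap F_2=\{e_2\}$, then for each $a>6$ the arcs of color $a$ leaving $X$ outnumber those entering $X$ by exactly one.
\end{itemize}

There is a path from $p'$ to $p$ that uses only edges of $B$ and forward arcs. Otherwise the vertices from which such a path reaches $p$ form a separating set $X$ with no entering arc and with $\delta(X)\cap B=\emptyset$. By $(*)$, every color occurs exactly once on $\delta(X)$. Then $X$ has odd size in $K$ and $|\delta(X)|=d$, contrary to~(2).

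Choose such a path $R$ with as few arcs as possible, and let $S$ be its set of arcs. By minimality, $R$ meets each component of $(V(L),B)$ in a subpath or not at all. This has two consequences. First, every arc of $S$ is a bridge of $(V(L),B\cup S)$, so every path from $p'$ to $p$ in this multigraph uses the arcs of $S$ forward. Second, the part of the closed curve $R+e_2$ outside a component of $(V(L),B)$ is connected. Hence every cycle in $B$ has all edges of $S\cup\{e_2\}$ on the same side.

Contract $S$ in $(V(L),B\cup S)$. Unless this merges $p$ and $p'$, apply Lemma~\ref{lem:swap} to the component containing them, and make the same color changes in $K$. Each legal $(i,j)$-swap keeps the coloring of $K$ proper, because at each vertex it changes both or neither of the edges of colors $i$ and $j$. This is clear outside $P\cup P'$. The swap affects a vertex of $P\cup P'$ only if $i,j\in[3]$, and then $e_i$ and $e_j$ have the same ends. In either case, we now have a path $R'$ from $p'$ to $p$ made of forward arcs of $S$ and edges of $B$ with colors in $\{2,\ldots,6\}$.

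Let $F_2'$ be the new class of color $2$, and redefine the directions of the arcs using $F'_2$. The set $F_2\mathbin{\triangle}F_2'$ is a union of edge-disjoint cycles in $B$. Each new face coloring arises from the old one by reversing black and white, for each of these cycles, on the side not containing $e_2$. Thus the arcs of $S$ keep their directions, and $(*)$ holds for the new coloring.

Suppose that $X$ is separating and no color other than $1$ is repeated on $\delta(X)$. The path $R'$ enters $X$. It cannot do so along an edge of $B$, since that edge would repeat the color of one of $e_2,\ldots,e_6$. So an arc enters $X$, and by $(*)$ two arcs of its color leave $X$, a contradiction.
\end{proof}

\subsection{Edge-colorings of planar $d$-graphs}

The switching operation below and the strategy of deleting one color class are taken from the earlier proofs~\cite{Guenin,DKK,CEKS,CES}. Lemma~\ref{lem:recolor} is the additional ingredient.

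\begin{proof}[Proof of Proposition~\ref{prop:edge}]
Take the least $d$ for which the statement fails, so $d\ge9$. Let $\mathcal H$ be the set of counterexamples for this $d$ with the least number $n$ of vertices. By~\cite[2.1]{CES}, the underlying simple graph of each $H\in\mathcal H$ is $3$-connected, and
\begin{equation}\label{eq:slack}
|\delta_H(X)|\ge d+2\quad\text{whenever $|X|$ is odd and $3\le|X|\le n-3$.}
\end{equation}
Faces refer to an embedding of this simple graph, and $m(uv)$ is the number of edges of $H$ between $u$ and $v$. We call $uv$ \emph{triple} if $m(uv)=3$.

A path $xuvy$ on four distinct vertices is a \emph{switching path} if $H+xy$ is planar. If $w$ is a common neighbor of adjacent vertices $u,v$, then there is a switching path $xuvw$: take $x\ne v$ next to $w$ in the cyclic order around $u$. If they have no common neighbor, a face at $uv$ supplies a switching path $xuvy$.

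\emph{Switching} on $xuvy$ deletes one copy each of $xu$ and $vy$ and adds one copy each of $uv$ and $xy$. Call the result $H'$. Degrees are unchanged, and every cut changes in size by $0$ or $\pm2$. A cut grows exactly when it separates $\{x,u\}$ from $\{v,y\}$. By~\eqref{eq:slack}, $H'$ is a planar $d$-graph.

\begin{claim}\label{cl:switch}
We have $H'\in\mathcal H$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $m(uv)\ge2$, and at least four edges of $H$ join $\{x,u\}$ to $\{v,y\}$;
\item $d=9$, and $m(uv)=m(xz)=m(yz)=3$ for some $z\notin\{x,u,v,y\}$.
\end{enumerate}
\end{claim}

Suppose that $H'$ is edge-colorable. A \emph{$uv$-color} is a color of an edge between $u$ and $v$. In no coloring of $H'$ does the new edge $xy$ have a $uv$-color, since undoing the switch within that color would color $H$. Call $X$ \emph{relevant} if it has odd size, contains $x,u$, and avoids $v,y$. Every relevant set has $|\delta_{H'}(X)|\ge d+2$.

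It suffices to find a coloring of $H'$ and a $uv$-color $j$ such that the cut of every relevant set repeats a color other than $j$. Indeed, the class $F_j$ can then be regarded as a perfect matching of $H$. Every color occurs an odd number of times on the cut of an odd set. So in $H'-F_j$ all such cuts have at least $d-1$ edges, and those of relevant sets have at least $d+1$. Hence $H-F_j$ is a planar $(d-1)$-graph. It is colorable by the choice of $d$, and so is $H$, a contradiction.

In case (a), apply Lemma~\ref{lem:recolor} to $H'$ with $P=\{x,u\}$, $P'=\{v,y\}$, and three copies of $uv$. The identification is planar because $P$ and $P'$ induce connected subgraphs of the planar multigraph $H+xy$.

In case (b), every coloring of $H'$ has four $uv$-colors. The new edge $xy$ and the six copies of $xz$ and $yz$ have seven distinct colors. As $d=9$, at least two of these six copies have $uv$-colors. The cut of a relevant set contains all copies of $xz$ or all copies of $yz$. So if $xz$ carries a $uv$-color $i$ and $yz$ carries a $uv$-color $i'$, any $uv$-color $j\notin\{i,i'\}$ works. Otherwise we may assume that $yz$ carries no $uv$-color. Apply Lemma~\ref{lem:recolor} with $P=\{x,u,z\}$, $P'=\{v,y\}$, and three copies of $uv$. The resulting coloring and color $j$ handle the relevant sets containing $z$. The colors on $uv$ and $yz$ are unchanged, so $xz$ carries two $uv$-colors. One of them differs from $j$, and it handles the other relevant sets. The claim is proved.

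\medskip
No member of $\mathcal H$ has $m(uv)\ge4$, since Claim~\ref{cl:switch}(a) would let us increase $m(uv)$ indefinitely. Consequently, in every member of $\mathcal H$:
\begin{enumerate}[label=(\roman*)]
\item no triple edge lies on a triangle or on a facial $4$-cycle;
\item if $d=9$, then no facial $5$-cycle has four or more triple edges.
\end{enumerate}
Otherwise Claim~\ref{cl:switch} would give a member with multiplicity $4$. For (ii), label the cycle $xuvyz$ so that all its edges except possibly $xu$ are triple.

Choose $H\in\mathcal H$ with as many triple edges as possible. For a face $f$, let $\ell(f)$ be its length and $m(f)$ the sum of the multiplicities of its edges. We show that
\begin{equation}\label{eq:face}
m(f)\le \tfrac d2\,(\ell(f)-2).
\end{equation}
For $\ell(f)\ge6$ this follows from $m(f)\le3\ell(f)$. For $\ell(f)=5$ we have $m(f)\le15$, and $m(f)\le13$ if $d=9$. For $\ell(f)=4$ we have $m(f)\le8$.

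Suppose that a triangular face $uvw$ violates~\eqref{eq:face}. By (i), we may assume $m(uv)=m(uw)=2$, so Claim~\ref{cl:switch}(a) applies to every switching path $xuvw$. If $m(vw)=2$, switching creates a triple edge on a triangle, contrary to~(i). Thus $m(vw)=1$ and $d=9$. Let $x',v,w,x$ be consecutive neighbors around $u$. The five other edges at $u$ are not all parallel, so $x\ne x'$ and $m(ux)+m(ux')\le5$. By symmetry, assume $m(ux)\le2$. Switching on $xuvw$ makes $uv$ triple. It destroys no triple edge, because $xu$ and $vw$ are not triple and multiplicity $4$ cannot arise. This contradicts the choice of $H$.

Summing~\eqref{eq:face} over all faces and using Euler's formula gives $dn\le d(n-2)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:covers}
Let $d$ be a positive odd integer. Every planar multigraph of odd girth at least $d$ has $d$ pairwise disjoint odd-cycle edge covers.
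\end{lemma}

\begin{proof}
For $d=1$, take all edges. For odd $d\ge3$, Naserasr~\cite{Nas07} proved that Proposition~\ref{prop:edge} for $d$ is equivalent to the following statement. Every planar graph of odd girth at least $d$ has a homomorphism to the Cayley graph of $\mathbb Z_2^{d-1}$ generated by the $d-1$ unit vectors and their sum. Apply this to the underlying simple graph, and label each edge by the generator of its image. On any cycle the labels sum to zero, so all $d$ labels occur with the same parity. Thus every label occurs on every odd cycle.
\end{proof}

\section{$(2k+1\colon k)$-colorings of planar graphs}\label{sec:proofs}

\subsection{Planar graphs of large girth}

We first select almost half of the edges of every cycle, in such a way that the selected edges have distinct ends forming an independent set. As in the construction of thin spanning trees by Oveis Gharan and Saberi~\cite{OS}, we confine the irregularities to the middles of long paths.

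\begin{lemma}\label{lem:half}
Let $G$ be a planar graph of girth at least $\lambda\ge50$. There are an independent set $I$ and an edge set $M=\{e_v:v\in I\}$, with $e_v$ incident with $v$, such that every cycle $C$ satisfies
\[
|M\cap E(C)|\equiv|C|\pmod 2
\qquad\text{and}\qquad
2\,|M\cap E(C)|\ge\Bigl(1-\frac{50}{\lambda}\Bigr)|C|.
\]
\end{lemma}

\begin{proof}
We can build $G$ from the empty graph by repeatedly adding a vertex of degree at most one or an \emph{ear}. Here an ear is a path $v_0\ldots v_L$ with $L\ge\lambda/5$ whose inner vertices are new and whose ends are old and possibly equal. To see this, consider a connected subgraph of $G$ of minimum degree at least two. If it is not a cycle, suppressing its vertices of degree two gives a planar multigraph of minimum degree at least three. This multigraph has a cycle with at most five edges, one of which represents an ear.

We define $I$, $M$, and an orientation during the construction. An isolated new vertex is not put in $I$. To \emph{propagate} from $u$ to a new neighbor $v$ means to direct $uv$ toward $v$, and to put $v$ in $I$, with $e_v=uv$, exactly when $u\notin I$. For a new vertex of degree one, we propagate from its neighbor.

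For an ear, propagate from $v_0$ up to $v_a$, where $a$ is chosen with $L/2-2<a\le L/2$ so that $v_a\notin I$. There are exactly two values $b\in\{a,\ldots,a+3\}$ for which propagation from $v_L$ down to $v_b$ leaves $v_b\notin I$. Note that $0<a\le b<L$, since $L\ge10$. We choose one of these values and perform that propagation. The subpath $v_a\ldots v_b$ is the \emph{gap} of the ear. We put none of its vertices in $I$ and direct its edges toward $v_b$.

The two choices of $b$ give numbers of $M$-edges on the ear that differ by one. If the ear lies on a cycle of the current graph, we choose $b$ so that one such cycle satisfies the required congruence. The congruence is linear over the cycle space, whose dimension grows by one, so it then holds for all cycles.

Every edge outside the gaps has exactly one end in $I$, and gap edges have none. Thus $I$ is independent. Every vertex has indegree at most one, except for one vertex in each gap.

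A path joining two different gaps has length at least $\lambda/10-3$. Indeed, consider the last step at which one of its edges was added. If this step created the later of the two gaps, the path runs along that ear from the gap to an end, which takes at least $L/2-3$ edges. Otherwise both ends of the path existed before this step, and the path contains a whole ear.

Now let a cycle $C$ meet $t$ gaps and contain $\beta\le3t$ gap edges. Then $|C|=2|I\cap V(C)|+\beta$. If $v\in I\cap V(C)$ and $e_v\notin E(C)$, then $v$ is a source of the oriented cycle $C$. This cycle has as many sources as sinks, and it has at most $t$ sinks. Therefore
\[
|C|-2|M\cap E(C)|\le\beta+2t.
\]
If $t\le1$, the right side is at most $5\le50|C|/\lambda$. If $t\ge2$, then $C$ contains $t$ edge-disjoint paths that join different gaps and use no gap edge. Hence $|C|\ge\beta+t(\lambda/10-3)$, and
\[
\frac{50}{\lambda}|C|\ge5t-\frac{50}{\lambda}(3t-\beta)\ge5t-(3t-\beta)=\beta+2t.\qedhere
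\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:oct}]
If the graph $G$ is bipartite, take $k$ empty transversals. Otherwise take $I$ and $M$ from Lemma~\ref{lem:half}, and let $d$ be the minimum of $|M\cap E(C)|$ over all odd cycles $C$. Then $d$ is odd and $2d>2k-2$, so $d\ge k$.

Let $G_0$ be the planar multigraph with edge set $M$ obtained by contracting all other edges. Each cycle of $G_0$ has edge set $M\cap E(C)$ for some cycle $C$ of $G$. By the congruence, $G_0$ has odd girth at least $d$. Lemma~\ref{lem:covers} gives pairwise disjoint odd-cycle edge covers $M_1,\ldots,M_k$ of $G_0$. Again by the congruence, every odd cycle of $G$ becomes a closed walk of odd length in $G_0$, so it meets every $M_i$. Thus the sets $Z_i=\{v\in I:e_v\in M_i\}$ are pairwise disjoint odd-cycle transversals of $G$ contained in $I$.

For each $i\in[k]$, properly color $G-Z_i$ with the colors $2i-1$ and $2i$. Give color $2k+1$ to all of $Z_1\cup\cdots\cup Z_k$. Every vertex receives exactly $k$ colors, and every color class is independent.
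\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Apply Proposition~\ref{prop:oct} with $\lambda=g=2k+49$.
\end{proof}

\subsection{Planar graphs of large odd girth}

We need three tools to remove short even cycles. The first is the case of even faces in the folding lemma of Klostermeyer and Zhang.

\begin{lemma}[\cite{KZ}]\label{lem:fold}
Let $Q$ be an even facial cycle of a plane graph of odd girth at least $g$. For some vertex of $Q$, identifying its two neighbors on $Q$ through the face gives a plane graph of odd girth at least $g$.
\end{lemma}

The second is a property of Stahl's homomorphism~\cite{Stahl} from $K(2k+1,k)$ to $K(2k-1,k-1)$.

\begin{lemma}\label{lem:stahl}
Let $k\ge2$, and let $z$ be a vertex of a $(2k+1\colon k)$-colorable graph $G$. Then $G-z$ has a $(2k-1\colon k-1)$-coloring in which all neighbors of $z$ receive the same set.
\end{lemma}

\begin{proof}
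We may assume that $z$ receives $\{k+2,\ldots,2k+1\}$. Put $J=\{k,k+1\}$ and replace each color set $X$ by
\[
X'=\begin{cases}
X\setminus\{\min X\}&\text{if }|X\cap J|=0,\\
X\setminus J&\text{if }|X\cap J|=1,\\
(X\setminus J)\cup\{\min([2k+1]\setminus X)\}&\text{if }|X\cap J|=2.
\end{cases}
\]
This is a $(k-1)$-subset of $[2k+1]\setminus J$. Let $X$ and $Y$ be disjoint. If $X$ gains an element $c$, then $Y\cap J=\emptyset$, and either $c\notin Y$ or $c=\min Y$. So $X'$ and $Y'$ are disjoint. Finally, each neighbor of $z$ has a $k$-subset $X$ of $[k+1]$, and then $X'=[k-1]$.
\end{proof}

The third is the standard extension property of trees.

\begin{lemma}\label{lem:tree}
Let $D$ be a connected bipartite graph, $U\subseteq V(D)$ a nonempty set, and $T$ a tree with an edge. Let $f\colon U\to V(T)$ be such that $d_D(u,u')-d_T(f(u),f(u'))$ is nonnegative and even for all $u,u'\in U$. Then $f$ extends to a homomorphism from $D$ to $T$.
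\end{lemma}

\begin{proof}
It suffices to add one vertex $v$ to $U$ while preserving the hypothesis. The balls of $T$ with centers $f(u)$ and radii $d_D(u,v)$ are pairwise intersecting subtrees, so they share a vertex $t$. The nonnegative numbers $d_D(u,v)-d_T(f(u),t)$, for $u\in U$, all have the same parity. If they are even, set $f(v)=t$. If they are odd, let $f(v)$ be any neighbor of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Put $g=2k+30\sqrt k+400$, and let $\lambda$ be the even integer with $7\sqrt k+99\le\lambda<7\sqrt k+101$. Since $50g\le(15\sqrt k+200)(7\sqrt k+99)$, we have
\begin{equation}\label{eq:param}
\Bigl(1-\frac{50}{\lambda}\Bigr)g\ge2k+15\sqrt k+200>2(k+\lambda)-2.
\end{equation}
Also $2\lambda+1<g$. For a vertex $z$ of a graph $G$, let $G^z$ arise by subdividing each edge at $z$ with $\lambda$ new vertices. This lengthens each cycle through $z$ by $2\lambda$. The theorem therefore follows from the next statement, which we prove by induction on $|V(G)|$.
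\begin{quote}
If $G$ is planar and $G^z$ has odd girth at least $g$ for some vertex $z$, then $G$ is $(2k+1\colon k)$-colorable.
\end{quote}

Suppose first that $G-z$ has girth at least $\lambda$. Then so does $G^z$. By~\eqref{eq:param} and Proposition~\ref{prop:oct}, $G^z$ is $(2(k+\lambda)+1\colon k+\lambda)$-colorable. Lemma~\ref{lem:stahl} allows us to delete $z$ and identify its neighbors to a new vertex $z$, while lowering the parameter $k+\lambda$ by one. This shortens every subdivided edge by one. After $\lambda$ such steps we have a $(2k+1\colon k)$-coloring of $G$.

Otherwise, let $Q$ be a shortest cycle of $G-z$. Its length is less than $\lambda$, and hence even. Embed $G$ with $z$ outside $Q$. Let $G_1$ consist of $Q$ and its interior, and let $G_2$ consist of $Q$ and its exterior. From now on, all colorings are $(2k+1\colon k)$-colorings.

\smallskip
\emph{Coloring the exterior.} The cycle $Q$ bounds a face of $G_2^z$. Apply Lemma~\ref{lem:fold} and merge parallel edges. This turns $Q$ into a path if $|Q|=4$, and otherwise into a facial cycle of length $|Q|-2$ with a pendant edge. Repeating the operation on the shorter cycle, we fold $Q$ onto a tree $T$ and keep odd girth at least $g$.

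Only vertices of $Q$ have been identified. The same identifications map $G_2$ onto a planar graph $G'$ with fewer vertices than $G$, and $(G')^z$ is a subgraph of the folded $G_2^z$. By induction, $G'$ is colorable. We obtain a coloring $\varphi$ of $G_2$ whose restriction to $Q$ is $\psi\circ f$, where $f\colon Q\to T$ is a homomorphism and $\psi$ is a coloring of $T$.

\smallskip
\emph{Coloring the interior.} The graph $G_1$ avoids $z$, so it has odd girth at least $g$. Fix $r\in V(Q)$. Let $D$ be the subgraph of $G_1$ induced by the vertices at distance at most $\lambda$ from $r$ in $G_1$, and let $W$ be the set of those at distance exactly $\lambda$. Then $D$ is connected, and it is bipartite because $2\lambda+1<g$.

Set $f(w)=f(r)$ for all $w\in W$. We check the hypothesis of Lemma~\ref{lem:tree} for $U=V(Q)\cup W$. The parity condition holds because $\lambda$ is even. For $u,u'\in V(Q)$, the minimality of $Q$ gives
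\[
d_D(u,u')=d_Q(u,u')\ge d_T(f(u),f(u')).
\]
For $u\in V(Q)$ and $w\in W$, the inequality $d_Q(u,r)\le\lambda/2$ gives
\[
d_D(u,w)\ge\lambda-d_Q(u,r)\ge d_Q(u,r)\ge d_T(f(u),f(w)).
\]
For two vertices of $W$ the inequality is trivial. So $f$ extends to a homomorphism from $D$ to $T$. Then $\psi\circ f$ is a coloring of $D$ that agrees with $\varphi$ on $Q$ and gives the set $\varphi(r)$ to all of $W$.

Contract $D$ in $G_1$ to one vertex $z'$ and merge parallel edges. The resulting planar graph $G''$ has fewer vertices than $G$. Every edge of $G_1$ leaving $D$ starts in $W$. Hence an odd cycle of length $\ell$ through $z'$ in $G''$ gives a closed walk of length $\ell+2\lambda$ through $r$ in $G_1$, and so $\ell+2\lambda\ge g$. Thus $(G'')^{z'}$ has odd girth at least $g$, and $G''$ is colorable by induction. Permute its colors so that $z'$ receives $\varphi(r)$. The colorings of $G_2$, $D$, and $G''-z'$ now combine to a coloring of $G$.
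\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ab}]
Put $s=a-2b$ and write $b=k_1+\cdots+k_s$ with integers $0\le k_i\le k$. The graph has a $(2k_i+1\colon k_i)$-coloring for each $i$: this is trivial if $k_i=0$, and otherwise follows from Theorem~\ref{thm:girth} or~\ref{thm:odd}. Use disjoint palettes for these colorings and take their union. Every vertex receives $b$ colors out of $2b+s=a$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have not proved Conjecture~\ref{conj} in its exact form. Theorem~\ref{thm:girth} improves the girth bound $4k+2$ only for $k\ge24$. In particular, it says nothing new about whether planar graphs of odd girth $7$ map to the Petersen graph.

The constant in Theorem~\ref{thm:girth} comes entirely from Lemma~\ref{lem:half}: a gap costs a cycle at most five units of length, and gaps are about $\lambda/10$ apart. A more careful placement of the gaps should reduce it.

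The term $\sqrt k$ in Theorem~\ref{thm:odd} balances the loss $50g/\lambda$ at the gaps against the loss $2\lambda$ inside short even cycles. It would be enough to find, in every planar graph of odd girth at least $g$, sets $I$ and $M$ as in Lemma~\ref{lem:half} that satisfy the congruence and have $|M\cap E(C)|\ge g/2-O(1)$ for all odd cycles $C$. The proof of Proposition~\ref{prop:oct} would then give Conjecture~\ref{conj} up to an additive constant.

\begin{thebibliography}{99}
\small
\bibitem{CEKS} M. Chudnovsky, K. Edwards, K. Kawarabayashi, and P. Seymour, Edge-colouring seven-regular planar graphs, \emph{J. Combin. Theory Ser. B} 115 (2015), 276--302.
\bibitem{CES} M. Chudnovsky, K. Edwards, and P. Seymour, Edge-colouring eight-regular planar graphs, \emph{J. Combin. Theory Ser. B} 115 (2015), 303--338; arXiv:1209.1176.
\bibitem{DKK} Z. Dvo\v{r}\'ak, K. Kawarabayashi, and D. Kr\'al', Packing six $T$-joins in plane graphs, \emph{J. Combin. Theory Ser. B} 116 (2016), 287--305.
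\bibitem{DSV} Z. Dvo\v{r}\'ak, R. \v{S}krekovski, and T. Valla, Planar graphs of odd-girth at least 9 are homomorphic to the Petersen graph, \emph{SIAM J. Discrete Math.} 22 (2008), 568--591.
\bibitem{Guenin} B. Guenin, Packing $T$-joins and edge colouring in planar graphs, manuscript, 2003.
\bibitem{HLW} X. Hu, J. Li, and Z. Wang, Weighted odd-cycle transversals and fractional colorings of planar graphs, arXiv preprint, October 2026.
\bibitem{KZ} W. Klostermeyer and C.-Q. Zhang, $(2+\epsilon)$-coloring of planar graphs with large odd-girth, \emph{J. Graph Theory} 33 (2000), 109--119.
\bibitem{LTWZ} L. M. Lov\'asz, C. Thomassen, Y. Wu, and C.-Q. Zhang, Nowhere-zero 3-flows and modulo $k$-orientations, \emph{J. Combin. Theory Ser. B} 103 (2013), 587--598.
\bibitem{Nas07} R. Naserasr, Homomorphisms and edge-colourings of planar graphs, \emph{J. Combin. Theory Ser. B} 97 (2007), 394--400.
\bibitem{Nas13} R. Naserasr, Mapping planar graphs into projective cubes, \emph{J. Graph Theory} 74 (2013), 249--259.
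\bibitem{Nas26} R. Naserasr, Jaeger conjecture and Jaeger-Zhang conjecture, arXiv:2611.08862.
\bibitem{OS} S. Oveis Gharan and A. Saberi, The asymmetric traveling salesman problem on graphs with bounded genus, \emph{Proc. SODA 2011}; arXiv:0909.2849.
\bibitem{PU} A. Pirnazar and D. H. Ullman, Girth and fractional chromatic number of planar graphs, \emph{J. Graph Theory} 39 (2002), 201--217.
\bibitem{RSST} N. Robertson, D. Sanders, P. Seymour, and R. Thomas, The four-colour theorem, \emph{J. Combin. Theory Ser. B} 70 (1997), 2--44.
\bibitem{Stahl} S. Stahl, $n$-tuple colorings and associated graphs, \emph{J. Combin. Theory Ser. B} 20 (1976), 185--203.
\bibitem{WuLu} Q. Wu and Y. Lu, A proof of the Chen--Raspaud conjecture, arXiv:2608.15257.
\end{thebibliography}

\end{document}
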